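\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\sssec}[1]{\subsubsection{}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\Ran}{\on{Ran}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Whit}{\on{Whit}}
\newcommand{\DS}{\on{DS}}
\newcommand{\BRST}{\on{BRST}}
\newcommand{\WFLE}{\on{WFLE}}
\newcommand{\gmod}{\hat{\mathfrak g}\text{-}\mathrm{mod}}
\newcommand{\lmod}{\hat{\mathfrak l}\text{-}\mathrm{mod}}
\newcommand{\KL}{\on{KL}(G)_{\on{crit}}}
\newcommand{\KLc}{\on{KL}(G,\chi)_{\on{crit}}}
\newcommand{\Gc}{\check G}
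\newcommand{\Mc}{\check M}
\newcommand{\Lc}{\check L}
\newcommand{\Tc}{\check T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fb}{\mathfrak b}
\newcommand{\mm}{\check{\mathfrak m}/\check M}
\newcommand{\nb}{\check{\mathfrak n}_M/\check B_M}
\newcommand{\Nh}{\widehat{\mathcal N}/\check M}
\newcommand{\Op}{\on{Op}_{\check G}}
\newcommand{\Opm}{\on{Op}_{\check G}^{\on{mer}}}
\newcommand{\Opf}{\on{Op}_{\check G}^{\on{mon-free}}}
\newcommand{\LS}{\on{LS}_{\check G}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
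\newcommand{\MM}{\mathbb M}
\newcommand{\WW}{\mathbb W}

\title{Wildly Ramified Fundamental Local Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Iwahori Fundamental Local Equivalence to wild ramification. Given a non-resonant polar part $\chi$ of any order at a point of a curve, we identify critical level Kac-Moody modules with level structure of type $\chi$ with ind-coherent sheaves on a Springer resolution of the space of opers of type $\chi$. This is an equivalence of factorization module categories. For $GL_n$ it covers every formal type that splits over the punctured disk. We also prove a Whittaker version with no restriction on the ramification.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\subsection{Motivation}

\sssec{}
Let $G$ be a connected reductive group and $X$ a smooth curve. A basic local input to the geometric Langlands theorem is the Fundamental Local Equivalence of \cite{GLC2},
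$$\on{FLE}:\KL\overset{\simeq}{\longrightarrow}\IndCoh^*(\Opf).$$
It is an equivalence of factorization categories, so it holds in families of points that move and collide.

\sssec{}
Nam \cite{Nam} allowed ramification at a fixed point $x_0\in X$. He extended $\on{FLE}$ to an equivalence of factorization module categories
$$\on{IFLE}:\on{IKL}(G)_{\on{crit}}\overset{\simeq}{\longrightarrow}\IndCoh^*(\Opm\underset{\LS^{\on{mer}}}{\times}\check\fn/\check B),$$
with Iwahori level structure on the left. The local systems on the right have a regular singularity and unipotent monodromy at $x_0$.

\sssec{}
The local program of Frenkel and Gaitsgory \cite{FG} makes no such restriction, and one would like a statement that includes irregular singularities. Natural level structures are supplied by Roche's types \cite{Ro}, whose geometry was studied by Kamgarpour and Schedler \cite{KS}. Irregular Verma and Wakimoto modules, and their relation to irregular opers, appear in \cite{FFT}, \cite{Fed}, \cite{Kam} and \cite{IM}. We are not aware of an earlier wildly ramified extension of $\on{FLE}$ to factorization module categories.

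\sssec{}
The construction in \cite{Nam} goes through factorization versions of the Arkhipov-Bezrukavnikov and Bezrukavnikov equivalences. We avoid the need for wild analogues of these. The Springer resolution is a blow-up of the nilpotent cone, so lifting the Drinfeld-Sokolov functor to it comes down to the vanishing of certain natural transformations. We show that this vanishing can be checked at $x_0$. At $x_0$, we reduce to the tame case for a Levi subgroup.

\subsection{Main Results}

\sssec{}
Fix a coordinate $t$ at $x_0$, and put $O=k[[t]]$ and $F=k((t))$. A \emph{polar part} is a finite sum
$$\chi=\sum_{i\geq0}\chi_i\,t^{-i-1}dt,\qquad \chi_i\in\check{\mathfrak t}=\mathfrak t^*.$$
Let $\Gc_i$ be the centralizer of $\chi_i,\chi_{i+1},\dots$, and put $\Mc=\Gc_0$. After conjugating $\chi$ by the Weyl group $W$, we assume that these Levi subgroups are standard.

\begin{defn}
The polar part $\chi$ is \emph{non-resonant} if every $w\in W$ with $w\chi-\chi\in X_*(\Tc)\,dt/t$ fixes $\chi$.
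\end{defn}

Every polar part with $\chi_0=0$ is non-resonant. For $GL_n$, every polar part becomes non-resonant after adding an element of $X_*(\Tc)\,dt/t$, which does not change the local system $d+\chi$.

\sssec{}
Let $P_i\subset G$ be the standard parabolic whose Levi is dual to $\Gc_i$, and put
$$J=\{g\in G(O)\ :\ g\bmod t\in B,\quad g\bmod t^{i+1}\in P_i\ \text{ for all } i\geq1\}.$$
We also write $\chi$ for the functional $h\mapsto-\on{Res}\langle\chi,h\rangle$ on $\mathfrak t(F)$, extended by zero on the root spaces. It is a character of $\fj=\on{Lie}J$, because $\chi_i$ is a character of $\on{Lie}P_i$. Let $\KLc$ be the factorization $\KL$-module category of Kac-Moody modules that are $(J,\chi)$-equivariant at $x_0$ and spherical elsewhere.

On the spectral side, let $\Op^\circ$ be the space of meromorphic opers that are monodromy-free away from $x_0$. We map $\nb$ to $\LS(D_{x_0}^\times)$ by $e\mapsto d+\chi+e\,dt/t$. In Section \ref{sec wfle} we prove

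\begin{thm}\label{main}
For every $G$ and every non-resonant $\chi$, there is an equivalence of pairs
$$\WFLE:(\KL,\KLc)\overset{\simeq}{\longrightarrow}\Bigl(\IndCoh^*(\Opf),\ \IndCoh^*\bigl(\Op^\circ\underset{\LS(D_{x_0}^\times)}{\times}\nb\bigr)\Bigr)$$
with first component $\on{FLE}$. It intertwines Drinfeld-Sokolov reduction with direct image to $\Opm$. Its fiber at $x_0$ is equivariant for the affine Hecke category of $M$.
\end{thm}

For $\chi=0$ the two sides are those of $\on{IFLE}$. The proof uses $\on{IFLE}$ only for the group $M$, and only at the point $x_0$.

\sssec{}
If we impose the Whittaker condition at $x_0$, no hypothesis on the ramification is needed. Let $\bC$ be the factorization module category of Kac-Moody modules with full level structure at $x_0$. In Section \ref{sec actions} we prove

\begin{thm}\label{whit}
There is an equivalence of pairs, with first component $\on{FLE}$,
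$$(\KL,\Whit(\bC))\simeq(\IndCoh^*(\Opf),\IndCoh^*(\Op^\circ)).$$
\end{thm}

\begin{rem}
One would like Theorem \ref{main} for every formal type. We do not prove it for resonant $\chi$, or for types that split only on a ramified cover of the disk; for these we have only Theorem \ref{whit}. Also, for $\chi=0$ the Hecke equivariance in \cite{Nam} holds over $\Ran_{x_0}$, while we establish it only at $x_0$.
\end{rem}

\subsection{The Structure of the Paper}

\sssec{}
Section \ref{sec fact} defines the categories and states the results that we quote. Section \ref{sec opers} studies opers of type $\chi$ and compares them with opers for a Levi subgroup.

\sssec{}
Section \ref{sec actions} makes the parallel comparison for categories with a loop group action, shows that Drinfeld-Sokolov reduction preserves compactness in families, and deduces Theorem \ref{whit}.

\sssec{}
Subsections \ref{ss rigid}--\ref{ss reduction} derive Theorem \ref{main} from its pointwise version, which is proved in Subsection \ref{ss point}.

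\section{Factorization}\label{sec fact}
\subsection{Factorization Basics}

\sssec{}
We follow the conventions of \cite{GLC2} and \cite[Section 1]{Nam}. The field $k$ is algebraically closed of characteristic zero, factorization is unital, and Kac-Moody modules and loop group actions are at the critical level. We use the $\check\rho(\omega_X)$-twisted form of $G$, trivialized at $x_0$ by $t$, so that the Whittaker character $\psi$ is defined. We write $\Whit$ for Whittaker coinvariants.

\sssec{}
Throughout, $S$ is an affine open subset of a power of $X$, mapping to $\Ran$ or $\Ran_{x_0}$ through some of its coordinates. For a sheaf of categories $\mathcal M$, we write $\mathcal M_S$ for the $\QCoh(S)$-linear category of its sections. We call a structure \emph{horizontal} if it is defined over $S_{dR}$.

We stratify $S$ by finitely many smooth affine varieties $\Sigma$, each of which is the intersection of a principal open set with the complement of the previous ones. We require that along $\Sigma$ the pattern of coincidences among the points is constant, and that each point has a local coordinate. By factorization, the restriction of a functor to $\Sigma$ is a tensor product of pointwise functors.

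\begin{lem}\label{strata}
A functor of factorization $\mathcal C$-module categories that is an equivalence at $x_0$, and has a continuous right adjoint over every $S$, is an equivalence.
\end{lem}
\begin{proof}
The right adjoint is $\QCoh(S)$-linear by rigidity. The unit and counit are isomorphisms on every stratum, hence are isomorphisms.
\end{proof}

\begin{prop}\label{res}\cite[Appendix C]{CFGY}
Let $\Phi:\mathcal C\to\mathcal C'$ be a strictly unital factorization functor and $\mathcal M'$ a factorization $\mathcal C'$-module category.
\begin{enumerate}
\item There is a factorization $\mathcal C$-module category $\on{Res}_\Phi\mathcal M'$ such that the category of $\mathcal C$-linear functors $\mathcal M\to\on{Res}_\Phi\mathcal M'$ is the category of morphisms $(\mathcal C,\mathcal M)\to(\mathcal C',\mathcal M')$ extending $\Phi$.
\item Suppose that such a morphism is strictly unital, that both components have continuous right adjoints, and that $\mathcal M_{x_0}\to\mathcal M'_{x_0}$ is an equivalence. Then $\mathcal M\simeq\on{Res}_\Phi\mathcal M'$.
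\end{enumerate}
\end{prop}

\sssec{}
On an ind-placid ind-scheme, $\IndCoh^*$ is compactly generated, and its compact objects are the bounded complexes with coherent cohomology \cite[Appendix A]{GLC2}. Ind-proper and ind-finite maps will be understood to be locally almost of finite presentation, so their direct images preserve compactness.

\begin{lem}\label{reflect}
Let $g$ be an ind-finite map of ind-placid ind-schemes with $g_*$ conservative. If $g_*c$ is compact, then so is $c$.
\end{lem}
\begin{proof}
Since $g_*$ is t-exact, $c$ is bounded, and we may assume it lies in the heart. Write $c$ as a filtered colimit of coherent sheaves $c_a$. As $g_*c$ is coherent, some $c_a\to c$ is surjective. The same argument applies to the kernel, so $c$ is coherent.
\end{proof}

\subsection{Main Characters of WFLE}

\sssec{}
We start with the geometric side. For $\underline x:S\to\Ran_{x_0}$, let $H_S$ be the group of maps $D_{\underline x}\setminus x_0\to G$. It maps to $LG_S$ and to $G(F)$. Put
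$$\bC_S=\bigl(\on{D-mod}_{\frac12}(G(F))\otimes\gmod_S\bigr)^{H_S}.$$
As in \cite{CFGY}, this is a factorization $\KL$-module category with a commuting action of $G(F)$. Its fiber at $x_0$ is $\gmod_{x_0}$.

If $K\subset G(F)$ is compact open with preimage $K_S\subset H_S$, and $\eta$ is a character of its Lie algebra, then $\bC_S^{K,\eta}=\gmod_S^{K_S,\eta}$. This category is compactly generated by the modules induced from $V\otimes\eta$, for $V$ a coherent representation of $K_S$.

\begin{defn}
We put $\KLc=\bC^{J,\chi}$, and abbreviate it to $\bM$.
\end{defn}

The Hecke category $\mathcal H_\chi$ of $(J,\chi)$-biequivariant D-modules on $G(F)$ acts on $\bM$ by factorization module endofunctors.

\sssec{}
We turn to the spectral side. Put $\bB=\IndCoh^*(\Opm)$. The ind-scheme $(\Opm)_S$ is a union of infinite-dimensional affine spaces, each of finite codimension in the next. The heart of $\bB_S$ consists of the discrete modules over its ring of functions, and $\bB_S^+$ is the bounded below derived category of the heart. Insertion of the unit in $\bB$ is t-exact.

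Using the space $\LS(D^\times_{\Ran_{x_0}})$ of local systems on $D_{\underline x}\setminus x_0$ from \cite{Bog}, put
$$\Op^\circ=\Opm\underset{\LS^{\on{mer}}}{\times}\LS(D^\times_{\Ran_{x_0}}).$$
Let $\Op'\to\Op^\circ$ be the $\on{Gr}_{\Gc,x_0}$-fibration that classifies extensions of the underlying bundle across $x_0$.

\sssec{}
Let $\mathcal N\subset\check{\mathfrak m}$ be the nilpotent cone and $\widehat{\mathcal N}$ its formal neighborhood. We map $\Nh$ to $\LS(D_{x_0}^\times)$ by $e\mapsto d+\chi+e\,dt/t$, and define factorization $\Opf$-module spaces
$$\cY=\Op^\circ\underset{\LS(D_{x_0}^\times)}{\times}\Nh,\qquad \cZ=\cY\underset{\mm}{\times}\nb.$$
Thus $\cZ$ is the space in Theorem \ref{main}. We denote the projections by
$$p:\cZ\to\cY,\qquad\iota:\cY\to\Opm,\qquad r:\cY\to\mm,\qquad\pi:\nb\to\mm.$$

By Proposition \ref{proper} below, $\Op'$, $\cY$ and $\cZ$ are ind-proper over $\Opm$, hence ind-placid. So $\IndCoh^*$ of each is a factorization module category, as in \cite[Section 1.4]{Nam}. We write $\bN=\IndCoh^*(\cY)$. We define $\IndCoh^*(\Op^\circ)$ by ind-proper descent, that is, as the colimit under direct image over the \v Cech nerve of $\Op'\to\Op^\circ$.

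\sssec{}\label{ample}
Let $\cO(1)$ be the pullback to $\nb$ of the anticanonical bundle of $\Mc/\check B_M$. It is very ample relative to $\pi$. Write the sum of the positive roots of $\Mc$ as a combination $\sum m_i\alpha_i$ of simple roots, and let $e_i$ be the simple root coordinates on $\check\fn_M$. The semi-invariant function $\prod e_i^{m_i}$ defines an injection
$$s:\cO(1)\longrightarrow\cO.$$

\subsection{Known Equivalences}

\sssec{}
We normalize the Feigin-Frenkel isomorphism as in \cite{Fr}. The normalization of \cite{GLC2} differs at most by the Chevalley involution, which does not affect the statements below.

\begin{prop}\label{fle}\cite{GLC2}
Drinfeld-Sokolov reduction defines a strictly unital factorization functor $\DS:\gmod\to\bB$. It sends a compact object to the bounded below object given by the semi-infinite complex with its action of the center. Its restriction $\Phi:\KL\to\bB$ is $\on{FLE}$ followed by direct image.
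\end{prop}

\begin{prop}\label{raskin}\cite{Ra1}
For $m\geq1$, let $\mathring I_m$ be the conjugate by $t^{-m\check\rho}$ of $\{g\in G(O):g\bmod t^m\in N\}$. For any $G(F)$-category $\bD$, we have $\Whit(\bD)=\on{colim}_m\bD^{\mathring I_m,\psi}$. Each $\bD^{\mathring I_m,\psi}\to\Whit(\bD)$ is fully faithful and has a continuous right adjoint. The functor $\DS$ induces $\Whit(\gmod_{x_0})\simeq\bB_{x_0}$.
\end{prop}

\begin{prop}\label{nam}\cite[Theorem 0.2.11, Section 4.2]{Nam}
For $\chi=0$ there is an equivalence $\bM_{x_0}\simeq\IndCoh^*(\cZ_{x_0})$ that intertwines $\DS$ with $\iota_*p_*$. It is equivariant for the affine Hecke category, which acts on the right hand side through Bezrukavnikov's equivalence.
\end{prop}

\subsection{The Inductive Step}\label{step}

\sssec{}
From now on $\chi$ is non-resonant. Adding a central polar part to $\chi$ twists Kac-Moody modules and $G(F)$-categories by a character, and translates opers and local systems by a central one-form. This affects none of our statements about the point $x_0$ or about $G(F)$-categories. We prove such statements by induction on the semisimple rank, with the following notation.

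\sssec{}
If $\chi$ is not central, we remove central terms so that its leading coefficient $\xi=\chi_n$ is not central. Here $n\geq0$. Let $\Lc=\Gc_n$ be the centralizer of $\xi$, and write $P_n=LU$. Choose a central cocharacter $\zeta$ of $L$ that is positive on $\fu$. The polar part $\chi$ is non-resonant for $L$, with the same $\Mc$. Its level subgroup $J_L\subset L(O)$ satisfies
$$J=U^-(t^{n+1}O)\cdot J_L\cdot U(O).$$
If $n\geq1$, then $\fj_L\supset t^n\fl(O)$. If $n=0$, then $J$ and $J_L$ are Iwahori subgroups.

\section{Opers of Type $\chi$}\label{sec opers}
\subsection{Normal Forms}

\sssec{}\label{bij}
Let $\phi$ be a scalar polar part not in $\mathbb Z\,dt/t$, and let $e$ be a nilpotent endomorphism of a vector space $V$. Then
$$d+\phi+e\,dt/t:V((t))\longrightarrow V((t))\,dt$$
is bijective, since its leading term on each $Vt^i$ is invertible. Note that a point of $\widehat{\mathcal N}$, over any ring, acts nilpotently in every representation.

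\begin{lem}\label{normal}
The map $\Nh\to\LS(D_{x_0}^\times)$ is a formally \'etale monomorphism. Its lift to the stack of meromorphic connections modulo $\Gc(O)$ is an ind-closed embedding, locally of finite presentation.
\end{lem}
\begin{proof}
On tangent complexes the first map is the inclusion of $\on{ad}e:\check{\mathfrak m}\to\check{\mathfrak m}$ into $\nabla:\check\fg((t))\to\check\fg((t))dt$. On $\check{\mathfrak m}t^i$ with $i\neq0$, the operator $i+\on{ad}e$ is invertible. For a root $\alpha$ outside $\Mc$, non-resonance applied to $s_\alpha$ gives $\alpha(\chi)\notin\mathbb Z\,dt/t$. So \ref{bij} shows that the inclusion is a quasi-isomorphism.

Let $A\subset\Tc$ be the common kernel of the characters $\nu$ with $\nu(\chi)\in\mathbb Z\,dt/t$. Non-resonance says that the centralizer of $A$ is $\Mc$. Suppose $g\in\Gc(R((t)))$ relates the connections attached to $e,e'\in\widehat{\mathcal N}(R)$. Applying \ref{bij} to the blocks of $g$ in a faithful representation, we find that $g$ commutes with $A$. So $g$ lies in $\Mc(R((t)))$ and commutes with $\chi$. Its coefficients then satisfy $ig_i+e'g_i-g_ie=0$, so $g$ is constant. Hence the map is a monomorphism.

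For the last assertion we use the splitting lemma \cite{BV}. Let $i\geq1$, and consider connections with a pole of order at most $i+1$ whose leading coefficient lies in the closed orbit of a semisimple element $\sigma$. Modulo $\Gc(O)$, these are the same as connections for the centralizer $Z(\sigma)$ with leading coefficient $\sigma$, modulo $Z(\sigma)(O)$. The proof solves for the gauge transformation order by order, by inverting $\on{ad}\sigma$ on its image, and works over any ring.

Applying this repeatedly and subtracting central terms, we reduce to $\chi=\chi_0\,dt/t$. If the adjoint action of the residue has no nonzero integer eigenvalue, a connection with a simple pole is equivalent to its polar part by a unique $g\equiv1\bmod t$. Finally, $e\mapsto\chi_0+e$ identifies $\Nh$ with the completion of $\check\fg/\Gc$ along a fiber of the Chevalley map.
\end{proof}

\begin{prop}\label{proper}
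The map $\Op'\to\Opm$ is ind-proper and $\iota$ is ind-finite. At $x_0$, the map $\iota$ is the formal completion along a union of finitely presented closed subsets, and $r$ is formally smooth.
\end{prop}
\begin{proof}
By Beauville-Laszlo gluing, $\Op'$ classifies an oper together with an extension of its bundle to $D_{\underline x}$ on which $\nabla$ is regular away from $x_0$. All extensions form a $\on{Gr}_{\Gc}$-fibration over $\Opm$. Once the order of the pole at $x_0$ is bounded, regularity imposes finitely many equations on each quasi-compact piece. So $\Op'$ is ind-proper over $\Opm$.

By Lemma \ref{normal}, $\cY$ is ind-closed in $\Op'$. That lemma, applied to $\chi$ at $x_0$ and to $0$ at the other points, also shows that $\iota$ is injective on field-valued points. So $\iota$ is ind-finite. At $x_0$ it is moreover a formally \'etale monomorphism, hence a formal completion.

At $x_0$, the map $\cY\to\Nh$ is a base change of $\Opm\to\LS^{\on{mer}}$. Write an oper as $\nabla=d+(f+v)dt$, with $f$ the principal nilpotent and $v\in\check\fb((t))$. To lift oper structures along a square-zero ideal $\mathfrak a$, it suffices that $\nabla$ map $\check\fg\otimes\mathfrak a((t))$ onto $(\check\fg/\check\fb)\otimes\mathfrak a((t))dt$. This follows, by induction on the principal grading, from the surjectivity of $\on{ad}f$ onto $\check\fg/\check\fb$.
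\end{proof}

\subsection{Flatness}

\begin{lem}\label{flat}
Let $Y$ be a union of classical placid affine schemes $Z$ along finitely presented closed embeddings. Let $r:Y\to\mathbb A/H$ be formally smooth, where $\mathbb A$ is a representation of a reductive group $H$.
\begin{enumerate}
\item For a coherent sheaf $\mathcal G$ on $\mathbb A/H$ and $i>0$, the inverse system $H^{-i}(r^*\mathcal G|_Z)$ is pro-zero.
\item Let $\mathbb A'\to\mathbb A$ be equivariant and proper, with $\mathbb A'$ smooth. Then
$$\IndCoh^*(Y)\underset{\QCoh(\mathbb A/H)}{\otimes}\QCoh(\mathbb A'/H)\overset{\simeq}{\longrightarrow}\IndCoh^*(Y\underset{\mathbb A/H}{\times}\mathbb A'/H).$$
\end{enumerate}
\end{lem}
\begin{proof}
Passing to the $H$-torsor over $Y$, we may assume that $H$ is trivial. Let $Z_l$ be the infinitesimal neighborhoods of the graph of $r$ in $Z\times\mathbb A$, and let $\widehat Z$ be their union. We map them to $\mathbb A$ by the second projection. By formal smoothness, $Z\to Y$ extends to a map $\widehat Z\to Y$ over $\mathbb A$.

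(1) The scheme $Z\times\mathbb A$ is flat over $\mathbb A$, and the situation comes by flat base change from one of finite type. So the Artin-Rees lemma gives an $l$ for which $\on{Tor}_i(\mathcal G,\cO_{Z_l})\to\on{Tor}_i(\mathcal G,\cO_Z)$ vanishes. The map $Z_l\to Y$ lands in some $Z'$, and the transition map from $Z'$ to $Z$ is then zero.

(2) The functor is fully faithful by base change and the projection formula, and it commutes with direct images in $Y$. A compact object of the target is a direct image from some $Z\times_{\mathbb A}\mathbb A'$, hence from $\widehat Z\times_{\mathbb A}\mathbb A'$. The latter is a completion of $Z\times\mathbb A'$. For it the claim follows from $\IndCoh^*(Z\times\mathbb A')=\IndCoh^*(Z)\otimes\QCoh(\mathbb A')$.
\end{proof}

\sssec{}\label{stratum}
Let $\cY^0$ denote $\cY_{x_0}$ for the polar part $0$. At a point, $\Opf=\cY^0\times_{\check\fg/\Gc}(0/\Gc)$. Over a stratum $\Sigma$ with $a$ points other than $x_0$, put
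$$Y_\Sigma=\Sigma\times(\cY^0)^a\times\cY_{x_0}.$$
This is a formal completion of $(\Opm)_\Sigma$, and it is formally smooth over $(\check\fg/\Gc)^a\times\mm$.

\begin{cor}\label{tensor}
We have $\IndCoh^*(\cZ)\simeq\bN\otimes_{\QCoh(\mm)}\QCoh(\nb)$. The functor $\iota_*:\bN_S\to\bB_S$ reflects compactness.
\end{cor}
\begin{proof}
The functor from the tensor product preserves compactness, so the first claim follows from Lemmas \ref{strata} and \ref{flat}(2). By Lemma \ref{flat}(2) for $Y_\Sigma$, on a stratum $\iota_*$ is a forgetful functor from a category of modules, followed by a fully faithful functor. So $\iota_*$ is conservative, and Lemma \ref{reflect} applies.
\end{proof}

\subsection{The Miura Map}

\sssec{}
Here we work at $x_0$, in the notation of Subsection \ref{step}. The Miura map $\mu:\on{Op}^{\on{mer}}_{\Lc}\to\Opm$ sends $d+(f_L+v)dt$ to $d+(f+v)dt$.

An oper of order at most $n+1$ can be written as $d+t^{-n-1}(f+v(t))dt$, with a unique power series $v(t)$ valued in the Kostant slice $\check{\mathfrak t}/\!/W$. For both $\Gc$ and $\Lc$ we pass to this form by the gauge transformation $t^{(n+1)\rho}$, where $\rho$ is the half-sum of the positive roots of $G$. Put
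$$C=\{\xi\}\ \text{ if }n\geq1,\qquad C=\xi-\rho+X_*(\Tc)\ \text{ if }n=0.$$
Let $Y_G$ be the space of opers of order at most $n+1$ with $v(0)$ in the image of $C$, and define $Y_L$ in the same way. By non-resonance, the images of $C$ in $\check{\mathfrak t}/\!/W_L$ and $\check{\mathfrak t}/\!/W$ are in bijection.

\begin{prop}\label{miura}
The map $\mu$ restricts to an isomorphism $Y_L\simeq Y_G$, and to an isomorphism $\cY^L_{x_0}\simeq\cY^G_{x_0}$ over $\Nh$.
\end{prop}
\begin{proof}
In the coordinates $v(t)$, the map $\mu$ is polynomial in $t$ and the $(t\partial_t)^jv$. On a component of $Y_L$ it is therefore triangular: the $i$-th coefficient of $\mu(v)$ is $A_iv_i$ plus a polynomial in the earlier coefficients. Its linearization acts on $t^i$, for every $i\in\mathbb Z$, by an operator $A_i$ plus terms of higher order.

We claim that all the $A_i$ are invertible. If $n\geq1$, then $\mu$ agrees modulo $t^n$ with the map $\check{\mathfrak t}/\!/W_L\to\check{\mathfrak t}/\!/W$, which is \'etale at $\xi$. If $n=0$, we compute at $\nabla=d+(f+c)dt/t$ with $c\in C$. The tangent space to opers is the cokernel of the injection $\nabla:\check\fn((t))\to\check\fb((t))dt$. The quotient of this complex by the one for $\Lc$ is the de Rham complex of $\check\fg/\check{\mathfrak p}^-$, where $\check P^-=\Lc\check U^-$. It is acyclic, because $\alpha(c)\notin\mathbb Z$ for $\alpha$ outside $\Lc$.

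Hence $\mu$ identifies $Y_L$ with $Y_G$, and also identifies their formal neighborhoods.

The Miura transform of a point $\nabla_L$ of $\cY^L_{x_0}$ is the $\check P^-$-connection $\nabla_L+(f-f_L)dt$. By \ref{bij} and induction on the central series, a unique element of $\check U^-((t))$ takes it to $\nabla_L$. This gives a map $\cY^L_{x_0}\to\cY^G_{x_0}$ over $\Nh$.

Now take a geometric point of $\cY^G_{x_0}$, and conjugate $e$ into $\check\fn_M^-$. This gives a horizontal $\check B^-$-reduction with induced $\Tc$-connection $d+\chi$. On the punctured disk, any horizontal Borel reduction of an oper is in generic position to the oper reduction \cite[Section 3.2]{FG}. So the oper is $d+(f+u)dt$, where $u\in\check{\mathfrak t}((t))$ and $u\,dt$ has polar part in $\chi+X_*(\Tc)dt/t$. It is the transform of $d+(f_L+u)dt$, which lies in $\cY^L_{x_0}\cap Y_L$. The same argument for $\Lc$ shows that all geometric points of $\cY^L_{x_0}$ lie in $Y_L$.

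Both spaces are formal completions by Proposition \ref{proper}, so they are determined by their geometric points. The claim follows.
\end{proof}

\section{Loop Group Actions}\label{sec actions}
\subsection{Levi Reduction}

\sssec{}
Let $\bD$ be a $G(F)$-category. We keep the notation of Subsection \ref{step}, and put $\bE=\bD_{U(F)}$. This is an $L(F)$-category, the critical levels being matched as usual by the determinant of $\fu(F)$.

For $x\in X_*(T)\otimes\mathbb R$, let $G_{x,q}$ be the Moy-Prasad subgroup whose Lie algebra is spanned by the $\fg_\alpha t^i$ with $i+\langle\alpha,x\rangle\geq q$. For $G_{x,q+}$ the inequality is strict. We use the same notation for $N$, $L$ and $U$. Averaging always means $*$-averaging.

\begin{lem}\label{clifford}
Let $n\geq1$, and let $R\subset G_{x,0}$ be pro-unipotent. Let $\eta$ be a functional on $\fg(F)$ that vanishes on $\fg_{x,n+}$ and is a character of $\on{Lie}R$. Let $\bar\eta$ be its image in the dual of $A=\fg_{x,n}/\fg_{x,n+}$, with stabilizer $R'\subset R$. Then the averaging functor
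$$\bD^{G_{x,n}R',\eta}\longrightarrow\bD^{G_{x,n+}R,\eta}$$
is fully faithful and has a continuous right adjoint. Its image consists of the objects whose Fourier support in $A^*$ lies in $R\bar\eta$.
\end{lem}
\begin{proof}
The vector group $A$ acts on $\bD^{G_{x,n+}}$. Fourier transform makes this an $R$-equivariant crystal of categories over $A^*$, with fiber $\bD^{G_{x,n},\eta}$ at $\bar\eta$. The orbit $R\bar\eta$ is closed, since $R$ is pro-unipotent. Equivariant objects supported on it are the same as $R'$-equivariant objects of the fiber, and up to a shift this identification is averaging.
\end{proof}

\sssec{}
For $n\geq1$, put
$$y=(n+1)\check\rho,\qquad K_G=G_{y,n}N_{y,0+},\qquad K_L=K_G\cap L(F).$$
Let $\psi_L$ be the Whittaker character of $L$, extended by zero. We consider three triples $(z,K,\eta)$:
$$\text{(i) }(0,J_L,\chi),\qquad\text{(ii) }(y,K_L,\chi+\psi_L),\qquad\text{(iii) }(y,K_L,\chi+\psi).$$
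In case (i) we also allow $n=0$. For $a\in\mathbb R$ and $x=z+a\zeta$, put
$$K^a=G_{x,n+}\cdot K\cdot U_{x,0}.$$
In case (iii) we allow only $a<0$, so that $\psi-\psi_L$ vanishes on $\fg_{x,n}$. In each case $\eta$ is a character of $\on{Lie}K^a$. Note that $J_L^0=J$, and that $K_L^a=K_G$ for $a<0$ close to $0$.

\begin{prop}\label{cover}
For $a\leq b$, averaging along $U\cap K^b$ is an equivalence $\bD^{K^a,\eta}\to\bD^{K^b,\eta}$. In cases (i) and (ii), the projection $\bD^{K^a,\eta}\to\bE^{K,\eta}$ is an equivalence.
\end{prop}

Case (i) is a categorical form of the fact that Roche's types are covers \cite{Ro}. The Iwahori case follows Raskin \cite{Ra2}.

\begin{proof}
If $n=0$, the $K^a$ are Iwahori subgroups and the functors are the standard intertwining functors, which are invertible.

Let $n\geq1$. The group $K^a$ jumps at a discrete set of values of $a$. Just before such a value it equals $G_{x,n}KU_{x,0+}$. Identify $A^*$ with the Lie algebra of $G_{x,0}/G_{x,0+}$, and use bars for images in this quotient. Then $\bar\eta$ lies in $\bar\fl$ and has semisimple part $-\xi$. So $\bar U$ acts simply transitively on $\bar\eta+\bar\fu$, which is the set of functionals agreeing with $\bar\eta$ on $\bar\fl+\bar\fu$. Lemma \ref{clifford} with $R=U_{x,0}$ gives
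$$\bD^{G_{x,n}U_{x,0+},\eta}\simeq\bD^{G_{x,n+}L_{x,n}U_{x,0},\eta}.$$
Imposing $(K,\eta)$-equivariance proves the first claim.

The category $\bE^{K,\eta}$ is the colimit over $a$ of $\bD^{KU_{x,0},\eta}$ under averaging. Each term is the colimit of $\bD^{K^a\cap K^b,\eta}$ over $b\geq a$, since these groups shrink to $KU_{x,0}$. The pairs with $b=a$ are cofinal, so $\bE^{K,\eta}=\on{colim}_a\bD^{K^a,\eta}$. This proves the second claim.
\end{proof}

\sssec{}\label{hecke}
The equivalence $\bD^{J,\chi}\simeq\bE^{J_L,\chi}$ is natural in $\bD$, and $\mathcal H_\chi$ is the category of endomorphisms of $\bD\mapsto\bD^{J,\chi}$. We thus get a monoidal functor $\mathcal H^L_\chi\to\mathcal H_\chi$ for which this equivalence is equivariant.

\subsection{Compactness}

\begin{prop}\label{heredity}
For any $G(F)$-category $\bD$, the projection $\bD^{J,\chi}\to\Whit(\bD)$ has a continuous right adjoint.
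\end{prop}
\begin{proof}
Averaging against $\psi$ along a subgroup of $N(F)$ does not change the image of an object in $\Whit(\bD)$.

If $\chi$ has at most a simple pole, then $J$ is the Iwahori subgroup $I$. The averaging functor $\bD^{I,\chi}\to\bD^{\mathring I_1,\psi}$ is convolution with a coherent twisted D-module on $G(F)/I$. This space is ind-proper, so convolution with the Verdier dual is a right adjoint. We conclude by Proposition \ref{raskin}.

Now let $n\geq1$. We have $\mathring I_{n+1}=G_{y,n+}N_{y,0}$, and $N$ acts freely on $f+\fb$. So by Lemma \ref{clifford} with $R=N_{y,0}$ and Proposition \ref{raskin}, the functors
\begin{equation}\label{emb}
\bD^{K_G,\chi+\psi}\to\Whit(\bD),\qquad\bE^{K_L,\chi+\psi_L}\to\Whit(\bE)
\end{equation}
are fully faithful and have continuous right adjoints.

Since $B^-(F)\cap K_L\subset J_L$, averaging along $N(F)\cap K_L$ defines a functor $\bE^{J_L,\chi}\to\bE^{K_L,\chi+\psi_L}$. Its composite with the second embedding in \eqref{emb} has a continuous right adjoint, by induction. Hence so does the functor itself.

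Choose $a\ll0$ so that $\psi=\psi_L$ on $K_L^a$. Then choose $b\ll0$ so that $B^-(F)\cap K_L^a\subset J_L^b$. Consider the averaging functors
$$\bD^{J,\chi}\longleftarrow\bD^{J_L^b,\chi}\longrightarrow\bD^{K_L^a,\chi+\psi}\longrightarrow\bD^{K_G,\chi+\psi}.$$
By Proposition \ref{cover}, the outer arrows are equivalences, and the middle one is identified with the functor of the previous paragraph. All three commute with the projection to $\Whit(\bD)$. We conclude using the first embedding in \eqref{emb}.
\end{proof}

\begin{lem}\label{kk}
For $m\geq1$, the functor $\DS:\bC_S^{\mathring I_m,\psi}\to\bB_S$ preserves compactness.
\end{lem}
\begin{proof}
We run the filtration argument of \cite{Ra1} over $S$ and with coefficients. Put $K=(\mathring I_m)_S$. It suffices to treat the module induced from $V\otimes\psi$, where $V$ is a coherent representation of $K\rtimes\check\rho(\mathbb G_m)$. Let $Q$ be its semi-infinite complex, normalized by the lattice $\fk\cap L\fn$. It has the PBW filtration, and the Kazhdan filtration by PBW degree minus $\check\rho$-weight.

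By the Koszul resolution, the associated graded of the PBW filtration is quasi-isomorphic to
$$C^\bullet\bigl(\fk\cap L\fn,\ \on{Sym}(L\fg/(\fk+L\fn))\otimes V\bigr).$$
The Kazhdan degrees in this complex are bounded below. So all sufficiently low steps of the Kazhdan filtration on $Q$ are acyclic, and its spectral sequence converges.

The associated graded of the Kazhdan filtration computes the sections of the sheaf attached to $V$ on $(f+\fk^\perp\cap L\fb)/(K\cap LN)$. By Kostant's theorem, this is the affine space of sections of the Kostant slice over $D_{\underline x}$ whose component of degree $d$ has a pole of order at most $md$ at $x_0$. The associated graded of the center acts through restriction to this space.

So $Q$ has one cohomology group. It has a filtration, bounded below, whose associated graded is coherent over the associated graded of the center. Hence it is coherent.
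\end{proof}

\begin{cor}\label{compact}
The functor $\DS:\bM_S\to\bB_S$ preserves compactness.
\end{cor}
\begin{proof}
Take $m\geq1$ at least the order of the pole of $\chi$. Then $\DS$ factors through the averaging functor $\bC_S^{J,\chi}\to\bC_S^{\mathring I_m,\psi}$. By Propositions \ref{heredity} and \ref{raskin} for $\bD=\bC_S$, this functor has a continuous right adjoint. Now apply Lemma \ref{kk}.
\end{proof}

\subsection{The Whittaker Equivalence}

\begin{proof}[Proof of Theorem \ref{whit}]
We show that both sides are $\on{Res}_\Phi\bB$, using Proposition \ref{res}(2).

By Proposition \ref{raskin} and Lemma \ref{kk}, the functor $\DS:\Whit(\bC)\to\bB$ preserves compactness and is an equivalence at $x_0$.

By Proposition \ref{proper}, the terms of the \v Cech nerve of $\Op'\to\Op^\circ$ are ind-proper over $\Opm$. So the direct image $\IndCoh^*(\Op^\circ)\to\bB$ preserves compactness. At $x_0$ we have $\Op^\circ=\Opm$ and $\Op'=\Opm\times\on{Gr}_{\Gc}$. The \v Cech nerve is then split, so the direct image is an equivalence at $x_0$.
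\end{proof}

\section{Wild FLE}\label{sec wfle}
\subsection{Rigidity}\label{ss rigid}

\sssec{}
The following pointwise statement is proved in Subsection \ref{ss point}, independently of Subsections \ref{ss rigid}--\ref{ss reduction}.

\begin{prop}\label{point}
There is an equivalence $\bM_{x_0}\simeq\IndCoh^*(\cZ_{x_0})$ that intertwines $\DS$ with $\iota_*p_*$. It is equivariant for the affine Hecke category of $M$, which acts on $\bM_{x_0}$ through a monoidal functor to $\mathcal H_\chi$.
\end{prop}

\sssec{}
Tensoring with $s:\cO(1)\to\cO$ is part of the action of the affine Hecke category. Since $\mathcal H_\chi$ acts on all of $\bM$, we obtain a factorization module autoequivalence $\Lambda$ of $\bM$ and a map $s:\Lambda\to\on{id}$, which recover \ref{ample} at $x_0$.

Let $\bB^\chi\subset\bB$ be the full factorization $\bB$-submodule category of objects whose $!$-restrictions to the strata are supported on $\cY_{x_0}$ in the factor at $x_0$. By Propositions \ref{proper} and \ref{res}(2), we have $\bN\simeq\on{Res}_\Phi\bB^\chi$. By Proposition \ref{point}, $\DS$ maps $\bM$ to $\bB^\chi$. So it lifts to a $\KL$-linear functor
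$$\Psi:\bM\longrightarrow\bN,\qquad\iota_*\Psi\simeq\DS.$$

Let $\bK$ be the category of $\KL$-linear functors $\bM\to\bN$. The category $\QCoh(\mm)$ acts on $\bK$ through $r$. Here is the main point of the construction.

\begin{prop}\label{rigid}
Let $\mathcal F$ be a coherent sheaf on $\mm$. Let $H$ be either $\Lambda^j$ with $j\in\mathbb Z$, or the cone of $s^j:\Lambda^j\to\on{id}$ with $j>0$. Then both complexes in
$$\Hom_\bK(\mathcal F\otimes\Psi,\Psi H)\longrightarrow\Hom(\mathcal F\otimes\Psi_{x_0},\Psi_{x_0}H)$$
are coconnective, and the map is injective on $H^0$.
\end{prop}

\sssec{}
Resolving $\mathcal F$, we may assume that it is a vector bundle. By Corollary \ref{compact}, the functor $\DS\circ H:\bM_S\to\bB_S$ has a continuous right adjoint. Define an endofunctor of $\bB_S$ by
$$\Pi=\iota_*\circ(\mathcal F\otimes\Psi)\circ(\DS\circ H)^R.$$
It is $\QCoh(S)$-linear and horizontal. For $S$ over $\Ran$ we put $\Pi=\Phi\Phi^R$.

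\begin{lem}\label{inj}
The functor $\Pi$ sends injective objects of $\bB_S^\heartsuit$ to connective objects.
\end{lem}
\begin{proof}
Call $E$ \emph{acyclic} if $\Hom(c,E)$ lies in degree $0$ for every coherent sheaf $c$. Injective objects are acyclic. The property passes to filtered colimits, hence to restrictions to principal open sets. By adjunction it passes to $!$-restrictions to closed subvarieties.

An injective $E$ has a finite filtration by its local cohomologies along the strata $i:\Sigma\to S$. Each of these is a filtered colimit of iterated extensions of objects $i_*(i^!E\otimes\mathcal V)$, where $\mathcal V$ is a symmetric power of the normal bundle. Since $i_*$ is t-exact and commutes with $\Pi$, it suffices to treat an acyclic object $E$ over a stratum.

At $x_0$, the functor $H$ is tensoring with a coherent sheaf $\mathcal Q$ on $\nb$. In the notation of \ref{stratum}, base change gives
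$$\Pi(E)=\underset{Z\subset Y_\Sigma}{\on{colim}}\ \mathcal Hom(r^*\mathcal G|_Z,E),\qquad\mathcal G=\cO_{0/\Gc}^{\boxtimes a}\boxtimes(\mathcal F^*\otimes\pi_*\mathcal Q).$$
For $S$ over $\Ran$, the factor at $x_0$ is omitted. The complex $\mathcal G$ is bounded, coherent and coconnective, so it suffices to treat each of its cohomology sheaves. For $\mathcal G$ a sheaf, acyclicity gives
$$H^j(\Pi(E))=\underset{Z}{\on{colim}}\ \Hom\bigl(H^{-j}(r^*\mathcal G|_Z),E\bigr).$$
This vanishes for $j>0$ by Lemma \ref{flat}(1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
\emph{Step 1: maps over a fixed $S$.} Let $u$ be the identity of $\bB_S$ or an insertion of the unit. By adjunction,
$$\Hom(u\iota_*(\mathcal F\otimes\Psi),\ u\circ\DS\circ H)=\Hom(u\Pi,u).$$
Consider first $k$-linear natural transformations. The functor $u\Pi$ is left Kan extended from $\bB_S^+$. On $\bB_S^+$, the t-exact functor $u$ is right Kan extended from finite complexes of injectives: its value on an object is the limit of its values on the stupid truncations of an injective resolution. So $\Hom(u\Pi,u)$ can be computed on the additive category of injectives.

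By Lemma \ref{inj}, this complex is coconnective, and a class in $H^0$ is determined by the maps $H^0(u\Pi(E))\to u(E)$ for $E$ injective. The same then holds for $\QCoh(S)$-linear transformations by the bar resolution, and for horizontal ones by the Spencer resolution.

\emph{Step 2: maps in $\bK$.} By Proposition \ref{res}(1), a map in $\bK$ is a map between morphisms of pairs $(\KL,\bM)\to(\bB,\bB)$ that is the identity on $\Phi$. It consists of horizontal transformations over the various $S$, coherently compatible with diagonals, factorization and insertion of the unit. Each compatibility takes place in one of the spaces of Step 1. So the mapping space in $\bK$ is a limit of discrete spaces. Hence it is discrete, and a map is determined by its components over the $S$. This proves coconnectivity, the pointwise case being $S=\on{pt}$.

\emph{Step 3: injectivity.} Suppose that a map vanishes at $x_0$, and let $\theta:\Pi\to\on{id}$ be its component over $S$. By factorization $\theta$ vanishes over each $\Sigma_{dR}$. It therefore vanishes over the formal completion of $S$ along $\Sigma$, that is, on all objects set-theoretically supported on one stratum.

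Any coherent sheaf $c\in\bB_S^\heartsuit$ embeds in a finite sum of such objects. Indeed, let $h\neq0$ be the principal open set defining the first stratum that meets the support of $c$. The sheaf $c$ is defined using finitely many variables, so its $h$-torsion is bounded. Thus $c$ embeds in $c[h^{-1}]\oplus c/h^lc$ for large $l$, and we repeat with $c/h^lc$.

By naturality, $H^0(\Pi(c))\to c$ vanishes for coherent $c$. Passing to filtered colimits, it vanishes for all objects of the heart. By Step 1, $\theta=0$.
\end{proof}

\subsection{Construction of WFLE}

\sssec{}
Consider the graded algebra
$$\cR=\bigoplus_{j\geq0}H^0\pi_*\cO(j)$$
on $\mm$. Since $\mathcal N$ is normal, $\cR_0=\cO_{\mathcal N}$ is a quotient of $\cO$. Since $\cO(1)$ is ample, $\nb$ is an open substack of $\on{Spec}(\cR)/\mathbb G_m$.

Let $\widetilde\Psi$ be the graded object $(\Psi\Lambda^j)_{j\in\mathbb Z}$ of $\bK$. At $x_0$ it is the functor $c\mapsto(p_*c(j))_j$, so $\widetilde\Psi_{x_0}$ is a graded $\cR$-module.

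\begin{prop}\label{module}
The $\cR$-module structure on $\widetilde\Psi_{x_0}$ extends uniquely to $\widetilde\Psi$.
\end{prop}
\begin{proof}
Let $\mathcal E$ and $\mathcal E_0$ be the inner endomorphism algebras of $\widetilde\Psi$ and $\widetilde\Psi_{x_0}$ in graded quasi-coherent sheaves on $\mm$. By Proposition \ref{rigid}, both are coconnective and $H^0\mathcal E\subset H^0\mathcal E_0$. An $\cR$-module structure on $\widetilde\Psi$, with all its coherences, is therefore just a homomorphism $\cR\to H^0\mathcal E$. We must show that $\cR\to H^0\mathcal E_0$ lands in $H^0\mathcal E$. As $\Lambda$ is invertible, it suffices to lift to $\bK$ each map
$$\cR_j\otimes\Psi_{x_0}\longrightarrow\Psi_{x_0}\Lambda^j.$$

Let $\mathcal I$ be the ideal of $\mathcal N$. The map $\mathcal I\otimes\Psi\to\Psi$ vanishes at $x_0$, so it vanishes by Proposition \ref{rigid}. This gives $\cR_0\otimes\Psi\to\Psi$. For $j>0$, the composite
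$$\cR_j\otimes\Psi\overset{s^j}{\longrightarrow}\cR_0\otimes\Psi\longrightarrow\Psi\longrightarrow\Psi\circ\on{cone}(s^j)$$
vanishes for the same reason. This gives $\cR_j\otimes\Psi\to\Psi\Lambda^j$. At $x_0$ both factorizations are unique, by coconnectivity, so they are the given maps.
\end{proof}

\sssec{}
We may now regard $\widetilde\Psi$ as a functor
$$\bM\longrightarrow\bN\underset{\QCoh(\mm)}{\otimes}\QCoh(\on{Spec}(\cR)/\mathbb G_m).$$
Restricting to the open substack $\nb$ and using Corollary \ref{tensor}, we obtain the $\KL$-linear functor
$$\WFLE:\bM\longrightarrow\IndCoh^*(\cZ).$$
At $x_0$, the functor $\widetilde\Psi$ is the equivalence of Proposition \ref{point} followed by direct image from this open substack. So $\WFLE_{x_0}$ is that equivalence. The adjunction maps
\begin{equation}\label{sections}
\Psi\Lambda^j(c)\longrightarrow p_*\bigl(\WFLE(c)(j)\bigr)
\end{equation}
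are isomorphisms at $x_0$, hence on all strata, hence everywhere. In particular $\iota_*p_*\WFLE\simeq\DS$.

\subsection{Reduction to the Pointwise Equivalence}\label{ss reduction}

\begin{prop}
The functor $\WFLE$ preserves compactness over every $S$.
\end{prop}

The idea of testing compactness on twisted direct images is due to Lin Chen; see \cite[Section 4.2]{Nam}.

\begin{proof}
Let $c\in\bM_S$ be compact, and put $c'=\WFLE(c)$. By Corollaries \ref{compact} and \ref{tensor}, each $\Psi\Lambda^j(c)$ is compact. By \eqref{sections}, so is each $p_*c'(j)$.

The bundle $\cO(1)$ defines a closed embedding $i$ of $\cZ_S$ in a projective bundle over $\cY_S$. By Beilinson's resolution of the diagonal, $i_*c'$ is a finite extension of shifted pullbacks of the $p_*c'(j)$, tensored with vector bundles. So $i_*c'$ is compact. By Corollary \ref{tensor}, $i_*$ is the forgetful functor from $i_*\cO$-modules, hence conservative. By Lemma \ref{reflect}, $c'$ is compact.
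\end{proof}

\sssec{}
As $\bM_S$ is compactly generated, Lemma \ref{strata} shows that $\WFLE$ is an equivalence. This proves Theorem \ref{main}, given Proposition \ref{point}.

\subsection{WFLE is a Pointwise Equivalence}\label{ss point}

\sssec{}
We work at $x_0$ and omit it from the notation. If $\chi$ is central, Proposition \ref{point} is Proposition \ref{nam}. Otherwise we use the notation of Subsection \ref{step}.

Semi-infinite cohomology of $\fu(F)$ is an $L(F)$-equivariant functor $\gmod_{U(F)}\to\lmod$; see \cite{GLC3}. By \ref{hecke}, it gives an $\mathcal H^L_\chi$-equivariant functor
$$\BRST:\gmod^{J,\chi}\longrightarrow\lmod^{J_L,\chi}.$$
These categories are compactly generated by the modules $\MM_\lambda$ and $\MM^L_\lambda$ induced from $\chi+\lambda$, for $\lambda\in X^*(T)$. Their bounded below parts are the bounded below derived categories of their hearts.

\sssec{}\label{wak}
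Let $\mathcal A_U$ be the vertex algebra of chiral differential operators on $U$. By \cite[Section 6.3]{Fr}, there is a homomorphism
$$V_{\on{crit}}(\fg)\longrightarrow\mathcal A_U\otimes V_{\on{crit}}(\fl),$$
homogeneous for $T$ and loop rotation, under which $\fu$ acts by translations on the first factor and $\fl$ acts diagonally. It respects PBW filtrations, and its symbol is the moment map
$$U\times\fu^-\times\fl\longrightarrow\fg,\qquad(g,v,v')\mapsto\on{Ad}_g(v+v').$$
It defines the Wakimoto functor $\WW(V)=\mathcal A_U\otimes V$.

The center acts on $\WW(V)$ through $\mu$. For $L=T$ this is \cite[Theorem 8.3.3]{Fr}. The general case follows, because the Borel realization for $G$ is the composite of the map above with the Borel realization for $L$, which is injective.

We also recall two facts on central supports (\cite[Section 3.7]{BD}, \cite[Chapter 9]{Fr}). A module generated by vectors killed by $t^i\fg(O)$ is supported on opers of order at most $i$. A module of highest weight $\nu$ is supported on opers of order at most $1$ with residue $-\nu-\rho$.

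Applied to $L$, after a central twist, these show that $\MM^L_\lambda$ is supported on $Y_L$. Its support determines $\langle\lambda,\zeta\rangle$, because $\zeta\in\fl$ is central in $\hat\fl$. By Proposition \ref{miura}, the supports of $\WW(\MM^L_\lambda)$ and $\WW(\MM^L_{\lambda'})$ are disjoint if $\langle\lambda,\zeta\rangle\neq\langle\lambda',\zeta\rangle$.

\begin{lem}\label{verma}
We have $\MM_\lambda\simeq\WW(\MM^L_\lambda)$.
\end{lem}

For statements of this kind, compare \cite[Section 6.3]{Fr}, \cite{Fed} and \cite{IM}.

\begin{proof}
Let $v$ be the generator of $\MM^L_\lambda$. The vector $1\otimes v$ is killed by $\fu(O)$ and is an eigenvector for $\fj_L$. The fields of $\fu^-$ are at most linear in those of $\fl$, which have poles of order at most $n+1$ on $v$. So $t^{n+1}\fu^-(O)$ kills $1\otimes v$, and we get a map $\MM_\lambda\to\WW(\MM^L_\lambda)$.

Suppose $n\geq1$, and fix a small rational $\epsilon>0$. Give $\fg_\alpha t^i$, and the corresponding vector field in $\mathcal A_U$, the degree $n-i-\epsilon\langle\alpha,\zeta\rangle$. Give the dual coordinate function the degree $i+\epsilon\langle\alpha,\zeta\rangle$. Commutators lower degrees by at least $n$, and the PBW generators of both modules have positive degree. Only the leading term $\chi^{\on{top}}$ of $\chi+\lambda$ survives in the associated graded. So the associated graded of our map is pullback along the moment map
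$$U(O)\times\fu^-(O)dt\times(\chi^{\on{top}}+\fj_L^\perp)\longrightarrow\chi^{\on{top}}+\fj_L^\perp+\fu^-(O)dt+t^{-n-1}\fu(O)dt.$$
A point of the target has leading coefficient in $-\xi+\fu$, and $\on{ad}\xi$ is invertible on $\fu$. Order by order, a unique element of $U(O)$ removes its $\fu$-component. So the moment map is an isomorphism. As the filtrations are bounded below, our map is an isomorphism too.

Suppose $n=0$. The two modules have the same graded character, so it suffices to prove surjectivity. Otherwise, take a vector of maximal weight $\chi+\lambda'$ in the cokernel. It is a highest weight vector, so comparing residues gives $\langle\lambda',\zeta\rangle=\langle\lambda,\zeta\rangle$ by non-resonance. On the other hand, $\WW(\MM^L_\lambda)$ is generated by $\cO(U(O))\otimes v$ over the negative nilpotent subalgebra of $\hat\fg$. Our vector thus comes from the nonconstant part of $\cO(U(O))$, which has negative $\zeta$-weights. This is a contradiction.
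\end{proof}

\sssec{}
Every object in the heart of $\lmod^{J_L,\chi}$ is built from quotients of the $\MM^L_\lambda$ by extensions and unions. So $\WW$ defines an exact functor between the hearts, and extends to a functor $\WW:\lmod^{J_L,\chi}\to\gmod^{J,\chi}$.

\begin{lem}\label{ds}
We have $\BRST\circ\WW\simeq\on{id}$ and $\DS_G\circ\WW\simeq\mu_*\circ\DS_L$.
\end{lem}
\begin{proof}
The module $\mathcal A_U$ is induced from the regular representation of $U(O)$. Let $\fu'\supset\fu(O)$ be a lattice subalgebra. By Shapiro's lemma, the cohomology of $\fu'$ in $\mathcal A_U$, with or without the twist by $\psi$, is concentrated in degree $\dim\fu'/\fu(O)$. The semi-infinite cohomology is the colimit of these groups, and it is the line spanned by the vacuum.

Without the twist, $\hat\fl$ acts trivially on this line, since the action is homogeneous for loop rotation and $\fl(O)$ kills the vacuum. With the twist, $\fn_L(F)$ acts trivially, by homogeneity under the subtorus of $T$ that fixes $\psi|_{\fu(F)}$.

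Both isomorphisms now follow by applying Hochschild-Serre to lattice subalgebras and passing to the colimit. The second is natural in the underlying $\fn_L(F)$-module. Hence it respects the action of the center of $\hat\fl$, through which the center of $\hat\fg$ acts by $\mu$.
\end{proof}

\begin{prop}\label{brst}
The functor $\BRST$ is an equivalence, with inverse $\WW$.
\end{prop}
\begin{proof}
By Lemmas \ref{verma} and \ref{ds}, it sends $\MM_\lambda$ to $\MM^L_\lambda$. Put $V=\MM^L_{\lambda'}$. We must show that
$$\Hom(\MM_\lambda,\WW(V))\longrightarrow\Hom(\MM^L_\lambda,V)$$
is an isomorphism. If $\langle\lambda,\zeta\rangle\neq\langle\lambda',\zeta\rangle$, both sides vanish, because the central supports are disjoint by \ref{wak}.

Suppose $\langle\lambda,\zeta\rangle=\langle\lambda',\zeta\rangle$. The source is the cohomology of $\fj$ relative to $T$, with coefficients in $\WW(V)$ twisted by $-\chi-\lambda$. The map restricts cochains to $\fj_L\ltimes\fu(O)$ and then passes to semi-infinite cohomology.

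We use the Hochschild-Serre filtration for the subalgebra $\fu(O)$. As a $U(O)$-module, $\mathcal A_U$ is cofree on $\on{Sym}(\fu(F)/\fu(O))$. So the first page is the part of weight $\lambda$ in
$$\textstyle\bigwedge^\bullet(\fj_L/\mathfrak t)^*\otimes\bigwedge^\bullet(t^{n+1}\fu^-(O))^*\otimes\on{Sym}(\fu(F)/\fu(O))\otimes V.$$
The two middle factors have strictly positive $\zeta$-weights apart from their constant terms. So only $\bigwedge^\bullet(\fj_L/\mathfrak t)^*\otimes V$ contributes, and it maps isomorphically to the complex that computes the target.
\end{proof}

\begin{proof}[Proof of Proposition \ref{point}]
By Proposition \ref{brst}, induction, and Proposition \ref{miura}, we have equivalences
$$\gmod^{J,\chi}\simeq\lmod^{J_L,\chi}\simeq\IndCoh^*(\cZ^L)\simeq\IndCoh^*(\cZ^G).$$
By Lemma \ref{ds}, the composite intertwines $\DS$ with $\iota_*p_*$. The first equivalence is equivariant for the affine Hecke category of $M$ by \ref{hecke}, and the second by induction. The third is equivariant because $\cY^L\simeq\cY^G$ is an isomorphism over $\Nh$.
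\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
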